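\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\vol}{vol}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sE}{\mathsf{E}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
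\newtheorem{claim}{Claim}

\title{Riemannian manifolds as leaves in closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Every connected Riemannian manifold is shown to be conformally equivalent to a leaf with trivial holonomy of a smooth foliation on a closed manifold; in particular, every connected manifold is a leaf. If it has bounded geometry and maps regularly to a product of trees, then it is isometric to a leaf of a transversely continuous foliation on a closed manifold.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s: intro}

A $C^\infty$ foliated space of dimension $n$ is locally the product of a ball in $\R^n$ and a topological space, the local transversal. Its changes of coordinates preserve the slices and have continuous leafwise derivatives of all orders. It is called Riemannian when it carries a leafwise metric with the same regularity. Two special cases matter here. If the space is compact and connected, with totally disconnected local transversals, it is a \emph{matchbox manifold}. If the local transversals are open subsets of $\R^q$, then the space is a topological manifold, and we speak of a \emph{$C^{\infty,0}$ foliation} of codimension $q$. The term \emph{$C^\infty$ foliation} keeps its usual meaning, with smoothness in all directions. See \cite{CandelConlon} for these notions.

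A Riemannian manifold has bounded geometry if its injectivity radius is positive and each covariant derivative of its curvature is bounded. Leaves of compact Riemannian foliated spaces have this property. \'Alvarez L\'opez and Barral Lij\'o proved the converse: a connected manifold of bounded geometry can be realized isometrically, with trivial holonomy, as a leaf of such a space \cite[Theorem~1.1]{AB17}. Later they showed that the space can be a matchbox manifold without holonomy \cite[Theorem~1.1]{AB20}. These ambient spaces are not manifolds in general, so both results leave open the original problem of Sondow \cite{Sondow}, which asks for leaves in closed manifolds. Our purpose is to replace the compact foliated space with a closed manifold. Let $F$ be the free group of rank two.

\begin{defn}\label{d: arboreal}
A connected Riemannian manifold $M$ of bounded geometry is \emph{arboreal} if, for some separated net $A\subset M$ and some $k\ge1$, there is a Lipschitz map $\varphi:A\to F^k$ whose fibers have bounded cardinality.\footnote{Here $F^k$ has a left invariant word metric. Such maps are called regular in \cite{BST}. The condition is independent of $A$, since nearest point maps between separated nets are regular.}
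\end{defn}

\begin{thm}\label{t: main}
Let $M$ be a connected Riemannian $n$-manifold.
\begin{enumerate}[{\rm(i)}]
\item\label{i: conformal} $M$ is conformally equivalent to a proper leaf with trivial holonomy of a $C^\infty$ foliation on a closed Riemannian manifold, whose dimension depends only on $n$.
\item\label{i: isometric} If $M$ is of bounded geometry and arboreal, then it is isometric to a leaf of a $C^{\infty,0}$ foliation on a closed topological manifold, equipped with a leafwise Riemannian metric. The closure of this leaf is a matchbox manifold, all of whose leaves have trivial holonomy in the ambient foliation.
\end{enumerate}
\end{thm}

Part~\eqref{i: conformal} requires neither bounded geometry nor completeness. Its conformal factor cannot be removed in general, because some manifolds of bounded geometry are not even quasi-isometric to leaves of $C^1$ foliations on closed manifolds, in any codimension \cite{AttieHurder}, \cite{Zeghib}. Part~\eqref{i: isometric} keeps the metric and gives up transverse differentiability instead. It strengthens the two realization statements quoted above for arboreal manifolds. It does not cover every manifold of bounded geometry, since arboreal manifolds have finite asymptotic dimension; the general isometric problem in closed manifolds is left open (Question~\ref{q: general}).

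Part~\eqref{i: conformal} is the one-leaf case of the next result, which says that any foliation can be closed up after adding transverse directions.

\begin{thm}\label{t: closing}
Let $\FF$ be a $C^\infty$ foliation of dimension $n$ on a Riemannian manifold $V$, not necessarily compact. There are a $C^\infty$ foliation of dimension $n$ on a closed Riemannian manifold $W$, a nonempty manifold $Z$, and a diffeomorphism of $V\times Z$ onto an open saturated subset of $W$ that maps $L\times\{z\}$ conformally onto a leaf, for all leaves $L$ of $\FF$ and all $z\in Z$. The manifold $W$ depends only on $n$ and $\dim V$.
\end{thm}

In the proof, the motion along the leaves is slowed down by a function $\phi$ that vanishes at infinity. The lost rank is restored by lifting the leaves to a compact solvmanifold, through a map $(\phi,f)$ to the affine group. If the metric is disregarded, a single foliation serves for all manifolds.

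\begin{thm}\label{t: universal}
For every $n$, there is a $C^\infty$ foliation on a closed manifold such that each connected $n$-manifold is diffeomorphic to one of its leaves with trivial holonomy.
\end{thm}

For part~\eqref{i: isometric}, the whole metric of $M$ has to be stored in one point of a finite-dimensional transversal. This is achieved by the following dynamical statement.

\begin{thm}\label{t: shifts}
Let $\omega$ be any map of $\Gamma=F^k$ to a compact metrizable space $C$, and let $q=2k+2^{k+1}$. There are an action of $\Gamma$ on $\R^q$ by homeomorphisms, a compact totally disconnected invariant set $K$ where the action is free, a point $t_0\in K$, and a continuous map $\Omega:K\to C$ such that $\Omega(\gamma t_0)=\omega(\gamma)$ for all $\gamma\in\Gamma$.
\end{thm}

Among connected manifolds of bounded geometry, being arboreal is preserved by coarse quasi-isometries and finite products. It holds if $\sup_x\vol B(x,R)$ grows polynomially, because graphs of uniform polynomial growth have injective Lipschitz maps to some $\Z^k$ \cite{KL} (the infinite case follows from the finite one by K\"onig's lemma). It also holds if $M$ is Gromov hyperbolic: then $M$ embeds coarsely quasi-isometrically in a real hyperbolic space \cite{BonkSchramm}, and therefore in a finite product of binary trees \cite{BDS}. Thus Theorem~\ref{t: main}-\eqref{i: isometric} applies, for instance, to all metrics of bounded geometry that are quasi-isometric to the standard one on $\R^a\times\HH^b$.

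In codimension one, all surfaces are leaves \cite{CantwellConlon}, whereas there are non-leaves in higher dimensions \cite{Ghys}, \cite{INTT}, \cite{AttieHurder}, including exotic copies of $\R^4$ in the $C^2$ setting \cite{MeninoSchweitzer}. Schweitzer recorded as open whether every open manifold is a leaf in some higher codimension \cite[Section~1]{Schweitzer}. In 2024 it was still not known whether any non-leaf of $C^0$ codimension one foliations is a leaf in higher codimension \cite[Section~1]{Menino}. Theorem~\ref{t: main}-\eqref{i: conformal} answers both questions affirmatively. It also recovers the existence of metrics of bounded geometry in every conformal class \cite{MullerNardmann}.

Several ideas used below come from earlier work. Flattening a metric by a rapid conformal change goes back to Greene \cite{Greene}, and the vector fields of Section~\ref{s: foliated structure} are modeled on those of conformally compact geometry \cite{Mazzeo}. Theorem~\ref{t: shifts} is proved by successive conjugations, in the spirit of Anosov--Katok \cite{AnosovKatok} and of the Denjoy--Rees technique \cite{BCL}, using towers as in \cite{GWY}, \cite{Kerr}. In Section~\ref{s: bounded geometry}, the immersion built from a colored net is adapted from \cite[Section~7]{AB17}, and the way of extracting a submanifold from an approximate equation resembles that of \cite{FMN}.

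\section{Preliminaries}\label{s: prelim}

Manifolds are Hausdorff and second countable. They are $C^\infty$ and without boundary unless otherwise indicated, and leaves have dimension $n\ge1$. On a foliated space, $C^\infty$ is understood in the leafwise sense of Section~\ref{s: intro}, and $d$ is the leafwise differential. Partitions of unity of this class exist \cite[Chapter~11]{CandelConlon}.

If a manifold is partitioned into connected integral manifolds of a $C^\infty$ plane field, then the plane field is integrable by the Frobenius theorem. Those integral manifolds are its leaves, since each of them is open in a leaf. We also need the version with parameters. Suppose that integrable plane fields $D_z$ on a manifold $B$ depend continuously on $z\in Z$, in the weak $C^\infty$ topology. Then their leaves define a $C^\infty$ foliated structure on $B\times Z$, whose local transversals are products of Euclidean balls and open subsets of $Z$. Its charts are obtained by composing the flows of the commuting lifts to $D_z$ of $n$ coordinate vector fields.

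The following theorems will be used.
\begin{itemize}
\item Any Riemannian $d$-manifold has a $C^\infty$ isometric immersion in some $\R^m$, with $m$ depending only on $d$ \cite{Nash}.
\item Topological manifolds of dimension at least $6$ have handle decompositions \cite[Essay~III, Theorem~2.1]{KS}. So any compact subset of such a manifold lies in the interior of a compact submanifold with boundary of codimension zero.
\item A continuous map from a closed subset of a metric space to a locally convex space has a continuous extension to the whole metric space \cite{Dugundji}.
\end{itemize}

Let $B_r$ be the open ball of radius $r$ and center $0$ in $\R^n$. A family of maps is said to be \emph{$C^\infty$ bounded} if the derivatives of each order, including zero, have a common bound. Let $(M,g)$ be of bounded geometry. Then the following holds for some $r>0$, with $3r$ below the injectivity radius \cite[Appendix~1]{Shubin}, \cite{Schick}. For the normal parametrizations $\kappa_x:B_{3r}\to B(x,3r)$, the metric coefficients, their inverses and the changes of coordinates are $C^\infty$ bounded. If $A$ is a maximal $r/2$-separated subset, then the balls of any given radius contain boundedly many points of $A$. Moreover there is a partition of unity $\{\lambda_a\}_{a\in A}$, with $\supp\lambda_a\subset B(a,r)$, such that the functions $\lambda_a\circ\kappa_x$ are $C^\infty$ bounded.

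\begin{lem}\label{l: flat}
Let $U$ be open in a closed manifold $W_0$, and let $v_1,\dots,v_m$ be $C^\infty$ vector fields on $U$. There is some $\phi\in C^\infty(W_0)$, positive on $U$ and zero elsewhere, such that the extensions by zero of $\phi v_i$ and $d\phi(v_i)$ are $C^\infty$ on $W_0$.
\end{lem}

\begin{proof}
Take a locally finite partition of unity $\{\beta_l\}_{l\ge1}$ of $U$ with compact supports. Then $\beta_l$, $\beta_lv_i$ and $d\beta_l(v_i)$ are $C^\infty$ on $W_0$. Choose $c_l>0$ so that their products by $c_l$ have $C^l$ norm at most $2^{-l}$. For $\phi=\sum_lc_l\beta_l$, the series defining $\phi$, $\phi v_i$ and $d\phi(v_i)$ converge in the $C^\infty$ topology on $W_0$.
\end{proof}

\section{Foliated structure of $W_0\times Q$}\label{s: foliated structure}

Given $m$, let $G=\R^+\times\R^m\times\R^m$ with the product
\[
(a,b,c)(a',b',c')=(aa',b+ab',c+a^{-1}c')\;.
\]
Let $\mu=3+2\sqrt2$. The lattice $\{\,(\alpha,\bar\alpha)\mid\alpha\in\Z[\sqrt2]\,\}\subset\R^2$, where the bar is Galois conjugation, is preserved by $\operatorname{diag}(\mu,\mu^{-1})$. Hence the elements $(\mu^i,b,c)$ with $i\in\Z$ and all pairs $(b_j,c_j)$ in this lattice form a discrete cocompact subgroup $\Lambda\subset G$. So $Q=\Lambda\backslash G$ is a closed manifold with a locally free right action of $G$.

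We write $(a,b)$ for $(a,b,0)$. Let $\sH$ and $\sE_e$ ($e\in\R^m$) be the vector fields on $Q$ generated by the subgroups $(\exp t,0)$ and $(1,te)$. Since $(a,b)^{-1}(a',b')=(a'/a,(b'-b)/a)$, any curve $(a(t),b(t))$ satisfies
\begin{equation}\label{velocity}
\frac{d}{dt}\,y\cdot(a,b)=\frac1a\,(\dot a\,\sH+\sE_{\dot b})\qquad(y\in Q)\;.
\end{equation}

Let $\Gr$ be the Grassmannian of $n$-planes in $\R^m$. Consider the following data:
\begin{itemize}
\item a closed topological manifold $W_0$, and an open set $U\subset W_0$ with a $C^{\infty,0}$ foliation $\FF$;
\item a $C^\infty$ map $f:U\to\R^m$ that is an immersion on each leaf;
\item a continuous map $P:W_0\to\Gr$ with $P(x)=df(T_x\FF)$ for $x\in U$;
\item a continuous function $\phi$ on $W_0$, positive and $C^\infty$ on $U$, and zero elsewhere.
\end{itemize}
For $x\in U$, let $v_x:P(x)\to T_x\FF$ be the inverse of $df$. For $e\in P(x)$, define tangent vectors at the points of $\{x\}\times Q$ by
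\begin{equation}\label{Theta}
\Theta_x(e)=
\begin{cases}
\big(\phi(x)\,v_x(e),\ d\phi(v_x(e))\,\sH+\sE_e\big)&\text{if $x\in U$}\\
(0,\sE_e)&\text{if $x\notin U$}\;.
\end{cases}
\end{equation}
The linear maps $\Theta_x$ are injective, so their images form a field $D$ of $n$-planes on $W_0\times Q$. Let $g_0$ be the metric on $D$ with $|\Theta_x(e)|=|e|$. Define also a homeomorphism
\[
\Psi:U\times Q\to U\times Q\;,\qquad\Psi(x,y)=\big(x,\,y\cdot(\phi(x),f(x))\big)\;.
\]

\begin{lem}\label{l: integral}
The space $W_0\times Q$ is partitioned into the following connected integral manifolds of $D$: the sets $\Psi(L\times\{y\})$, for leaves $L$ of $\FF$ and $y\in Q$, and the orbits of the group $\{1\}\times P(x)$ in $\{x\}\times Q$, for $x\notin U$. On $L\times\{y\}$, the metric $\Psi^*g_0$ is $\phi^{-2}$ times the metric induced by $f$.
\end{lem}

\begin{proof}
For $w\in T_x\FF$, equation~\eqref{velocity} gives
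\[
d\Psi(w,0)=\Big(w,\frac{d\phi(w)\,\sH+\sE_{df(w)}}{\phi(x)}\Big)=\frac1{\phi(x)}\,\Theta_x(df(w))\;.
\]
This proves the assertions over $U$. Over $x\notin U$, the vector fields $\sE_e$ with $e\in P(x)$ generate the locally free action of $\{1\}\times P(x)$.
\end{proof}

\begin{prop}\label{p: smooth}
Let $W_0$, $U$, $\FF$, $f$ and $P$ be as above, all of them $C^\infty$ in the usual sense. Then $\phi$ can be chosen so that $D$ is tangent to a $C^\infty$ foliation on $W_0\times Q$, whose leaves are described by Lemma~\ref{l: integral}, and $g_0$ is the restriction of a Riemannian metric on $W_0\times Q$.
\end{prop}

\begin{proof}
Let $v_i(x)$ be the image by $v_x$ of the orthogonal projection to $P(x)$ of the $i$-th vector of the standard basis. Then $v_x(e)=\sum_ie_iv_i(x)$ for $e\in P(x)$. Take $\phi$ given by Lemma~\ref{l: flat} for the vector fields $v_i$. Then~\eqref{Theta} is an injective $C^\infty$ homomorphism from the pull-back of the tautological bundle of $\Gr$ to $T(W_0\times Q)$. Thus $D$ and $g_0$ are $C^\infty$, and $D$ is integrable by Lemma~\ref{l: integral}. Finally, extend $g_0$ using any metric on a complement of $D$.
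\end{proof}

\begin{prop}\label{p: continuous}
Let $N$ be a topological manifold with a $C^{\infty,0}$ foliation $\FF$ and a leafwise Riemannian metric $g$. Any compact saturated set $X\subset N$ is isomorphic, as a Riemannian foliated space, to a saturated set of a $C^{\infty,0}$ foliation on a closed topological manifold with a leafwise metric. Corresponding leaves have isomorphic holonomy groups in the two ambient foliations.
\end{prop}

\begin{proof}
After multiplying the transversals by $\R^6$, we can assume that $\dim N\ge6$. Finitely many leafwise coordinates, multiplied by bump functions, give a $C^\infty$ map $f:N\to\R^m$ that is a leafwise immersion near $X$. Replace $N$ with such a neighborhood of $X$. Take a $C^\infty$ function $\phi:N\to[0,1]$, with compact support and equal to $1$ near $X$, and let $U=\{\phi>0\}$. Let $N_1\subset N$ be a compact submanifold of codimension zero with $\supp\phi\subset\Int N_1$. Let $W_0$ be the double of $N_1$, containing $N_1$ as one half. Extend $\phi$ by zero to $W_0$, and extend $P=df(T\FF)$ by reflection.

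We have $d\phi=0$ at the zeros of $\phi$, because $\phi\ge0$. So the first expression of~\eqref{Theta} is valid on the whole of $\Int N_1$. Hence $D$ is $C^\infty$ on the product of any plaque of $\Int N_1$ and $Q$, and it depends continuously on the plaque. It is integrable there by Lemma~\ref{l: integral}. The Frobenius theorem with parameters gives a $C^{\infty,0}$ foliation on $\Int N_1\times Q$.

For $x\notin\supp\phi$, the plane field $D$ is $C^\infty$ and integrable on $\{x\}\times Q$, and it depends continuously on $x$. This gives a $C^{\infty,0}$ foliation on $(W_0\setminus\supp\phi)\times Q$. The two structures agree on the overlap: they have the same leaves, and the image by $\Theta$ of a $C^\infty$ local frame of $P$ is a $C^\infty$ local frame for both of them.

Equip the resulting foliation on $W_0\times Q$ with the leafwise metric $\phi\cdot\operatorname{pr}_1^*g+(1-\phi)g_0$. The map $\Psi$ identifies the open saturated set $U\times Q$ with the product of $\FF|_U$ and the foliation of $Q$ by points. Since the leaves in $X$ are leaves of $\FF|_U$ and $\phi=1$ on $X$, the set $\Psi(X\times\{y\})$ has the stated properties for any $y\in Q$.
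\end{proof}

\section{Universality}\label{s: universality}

To apply Proposition~\ref{p: smooth} to an arbitrary foliation, the Gauss map of $f$ must extend to a closed manifold. We arrange this by making it one of the ambient coordinates.

\begin{proof}[Proof of Theorem~\ref{t: closing}]
Let $d=\dim V$, and take an isometric immersion $f_0:V\to\R^m$, with $m$ depending only on $d$. Let $\Fl$ be the closed manifold of flags $P\subset P'\subset\R^m$ with $\dim P=n$ and $\dim P'=d$. Let $\tau$ be the vector bundle on $\Fl$ with fibers $P'$. On $V_1=V\times O(m)$, define
\[
\sigma:V_1\to\Fl\;,\qquad\sigma(x,u)=\big(u\,df_0(T_x\FF)\subset u\,df_0(T_xV)\big)\;.
\]
This map is a submersion because $O(m)$ acts transitively on $\Fl$. Moreover $TV_1$ is the direct sum of $\sigma^*\tau$ and a trivial bundle.

Fix a vector bundle $\nu$ on $\Fl$ such that $\nu\oplus T\Fl$ is trivial. Let $l=2\dim V_1+1$, and let $E$ be the total space of $\tau\oplus\nu\oplus\R^l$, with a fiberwise scalar product. A proper embedding $h:V_1\to\R^l$ defines a proper embedding $i=(\sigma,0,h):V_1\to E$ over $\Fl$.

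\begin{claim}\label{cl: tube}
For some $c$, the map $i$ extends to an open embedding $V_1\times\R^c\to E$ whose composite with $E\to\Fl$ is $(z,\xi)\mapsto\sigma(z)$.
\end{claim}

Let $\NN\subset\sigma^*E$ be the orthogonal complement of $di(\ker d\sigma)$. As $\sigma$ is a submersion, $\NN$ is a complement of $di(TV_1)$ in $i^*TE$. Both $TV_1$ and $i^*TE\cong\sigma^*(T\Fl\oplus\tau\oplus\nu)\oplus\R^l$ are stably isomorphic to $\sigma^*\tau$, so $\NN$ is stably trivial. Its rank $c$ is greater than $\dim V_1$, and therefore it is trivial. The map $\NN\to E$, $(z,\xi)\mapsto i(z)+\xi$, lies over $\Fl$, and it embeds a neighborhood of the zero section as an open set \cite[Section~4.5]{Hirsch}. Claim~\ref{cl: tube} follows by compressing the fibers of $\NN$ into that neighborhood.

Let $W_0$ be the sphere bundle of $E\oplus\R$, which contains $E$ as an open subset over $\Fl$. Let $P$ be the composite $W_0\to\Fl\to\Gr$. By Claim~\ref{cl: tube}, we can consider $U=V\times O(m)\times\R^c$ as an open subset of $W_0$. Foliate it by the sets $L\times\{(u,\xi)\}$, and let $f(x,u,\xi)=uf_0(x)$. Then $f$ is an isometric immersion on every leaf, and $P$ extends its Gauss map. The result follows from Proposition~\ref{p: smooth} and Lemma~\ref{l: integral}, with $W=W_0\times Q$, $Z=O(m)\times\R^c\times Q$, and the diffeomorphism $\Psi$.
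\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: main}-\eqref{i: conformal}]
Apply Theorem~\ref{t: closing} to the foliation of $M$ with a single leaf. The leaves $M\times\{z\}$ of the open saturated set $M\times Z$ are proper and have trivial holonomy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: universal}]
By Theorem~\ref{t: closing}, it is enough to find a submersion $V\to\R$ having all connected $n$-manifolds among its fibers, up to diffeomorphism.

Call a compact connected $n$-manifold, possibly with boundary, a \emph{block}. There are countably many blocks up to diffeomorphism. An \emph{extension} of a block $K$ is a block containing $K$ as a submanifold of its interior. Up to diffeomorphisms that are the identity on $K$, there are countably many extensions of $K$. Indeed, for each block $K'$, the space of embeddings $K\to\Int K'$ is second countable, and the orbits of the diffeomorphism group of $K'$ are open in it by the isotopy extension theorem \cite[Section~8.1]{Hirsch}.

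So we can choose blocks $K_w$, indexed by the nonempty finite words $w$ in the alphabet $\N$, as follows. The words of length one represent all blocks, and the blocks $K_{wi}$ ($i\in\N$) are extensions of $K_w$ representing all of its extensions. Any connected $n$-manifold $M$ is the union of a sequence of blocks, each of them an extension of the previous one; the sequence is constant if $M$ is closed. By induction, $M$ is diffeomorphic to the union of the blocks $K_w$, where $w$ runs through the initial segments of some infinite word $\alpha$.

Take nonempty bounded open intervals $I_w$ with $\overline{I_{wi}}\subset I_w$, which are disjoint for different words of the same length. Define $V$ by gluing the manifolds $\Int K_w\times I_w$ along the inclusions $\Int K_w\times I_{wi}\subset\Int K_{wi}\times I_{wi}$. The second factor projections define a submersion $V\to\R$. Two points with the same image belong to a common open piece $\Int K_w\times I_w$, so $V$ is Hausdorff. It is also second countable. The intervals of the initial segments of $\alpha$ have a common point, whose fiber is diffeomorphic to $M$.
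\end{proof}

\section{Actions of products of free groups}\label{s: actions}

Let $\Gamma=F^k$ and $J=2^k$, and suppose that $\Gamma$ acts on a compact totally disconnected space $K_0$. A \emph{tower} is a pair $(B,S)$, with $B\subset K_0$ clopen and $S\subset\Gamma$ finite. Its \emph{levels} are the sets $\sigma B$, for $\sigma\in S$. A \emph{castle} is a finite family of towers all of whose levels are pairwise disjoint. For a finite set $E\subset\Gamma$, a collection of castles is \emph{$E$-wide} if every point of $K_0$ belongs to a level $\sigma B$ of one of their towers $(B,S)$ with $E\sigma\subset S$.

\begin{lem}\label{l: base}
There is an action of $\Gamma$ on $Z=\R^{2k}$ with a nonempty compact totally disconnected invariant set $K_0$ that has an $E$-wide collection of $J$ castles for every finite $E\subset\Gamma$. The action on $K_0$ is free.
\end{lem}

\begin{proof}
Taking products of actions and of castles, we can assume that $k=1$. Let $E_i\subset F$ be the set of elements of length at most $i$. The sets $E_i\gamma$ are the balls of radius $i$ in a Cayley tree, and trees have asymptotic dimension at most one \cite[Chapter~9]{Roe}. So there are two families $\UU_i^1$ and $\UU_i^2$, each consisting of disjoint nonempty sets of uniformly bounded diameter, such that every $E_i\gamma$ is contained in a member of one of them.

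For $U\in\UU_i^j$, choose $\gamma_U\in U$ and let $S_U=U\gamma_U^{-1}$. For given $i$, there are finitely many sets $S_U$. Define $\xi_i^j(\gamma)=S_U$ if $\gamma=\gamma_U$ for some $U\in\UU_i^j$, and $\xi_i^j(\gamma)=\emptyset$ otherwise. Then $\xi=(\xi_i^j)$ is a point in a countable product of finite sets, where $F$ acts by $(\gamma\zeta)(\delta)=\zeta(\delta\gamma)$. Let $K_0$ be its orbit closure.

For fixed $i$ and $j$, consider the towers $(B_S,S)$, where $S\ne\emptyset$ and $B_S=\{\,\zeta\in K_0\mid\zeta_i^j(1)=S\,\}$. We have $\gamma\xi\in\sigma B_S$ just when $\gamma=\sigma\gamma_U$ for some $U\in\UU_i^j$ with $S_U=S$. Thus the conditions stating that these are two $E_i$-wide castles hold on the orbit of $\xi$. They hold on $K_0$ because the levels are clopen. If $\gamma\ne1$, then $\{1,\gamma\}$-wideness puts any $z$ and $\gamma z$ in different levels of one tower, so the action is free.

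It remains to extend the action, using Klee's trick \cite{Klee}. Embed $K_0$ in $\R\equiv\R\times\{0\}\subset\R^2$. For a homeomorphism $h$ of $K_0$, let $h_\pm:\R\to\R$ be continuous extensions of $h^{\pm1}$. The successive application of
\[
(a,b)\mapsto(a,b+h_+(a))\;,\qquad(a,b)\mapsto(a-h_-(b),b)\;,\qquad(a,b)\mapsto(b,a)
\]
is a homeomorphism of $\R^2$ that extends $h$. Do this for the two free generators of $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: shifts}]
Since $C$ is a continuous image of the Cantor set, we can assume that $C=\{0,1\}^{\Z^+}$. Let $\omega_l(\gamma)\in\{0,1\}^l$ consist of the first $l$ entries of $\omega(\gamma)$. Take $Z$ and $K_0$ from Lemma~\ref{l: base}, a point $z_0\in K_0$, and a finite symmetric generating set $E_0\subset\Gamma$ containing $1$.

Choose castles $\CC_{l,1},\dots,\CC_{l,J}$ by induction on the \emph{stage} $l\ge1$. At every stage they are $E_0$-wide. At stage $l+1$, they are also $E_0S$-wide for all towers $(B,S)$ of stage $l$. There are finitely many maps $S\to\{0,1\}^l$ with $(B,S)$ of stage $l$. Number them with distinct integers in $[0,N_l]$, for some integer $N_l\ge1$.

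For $\delta\in\Gamma$, define the \emph{digit} $d_l(\delta)\in\{0,\dots,N_l\}^J$ as follows. If $\delta z_0$ belongs to a level $\sigma B$ of a tower $(B,S)\in\CC_{l,j}$, then $d_{l,j}(\delta)$ is the number of the map
\[
S\to\{0,1\}^l\;,\qquad\sigma'\mapsto\omega_l(\sigma'\sigma^{-1}\delta)\;.
\]
Otherwise, $d_{l,j}(\delta)=0$. The next claim says that each digit can be computed from those entries of the following one that do not change under the generators.

\begin{claim}\label{cl: reading}
There are open sets $O_{l,j}\subset Z$ and continuous maps $f_l=(f_{l,j}):Z\times\R^J\to[0,N_l]^J$, with $\{f_l(z,\cdot)\}_{z\in Z}$ uniformly equicontinuous for each $l$, satisfying the following for all $\nu\in E_0$:
\begin{enumerate}[(a)]
\item\label{i: constant} $f_{l,j}(\nu z,\cdot)=f_{l,j}(z,\cdot)$ if $z\in O_{l,j}$, and $d_{l,j}(\nu\delta)=d_{l,j}(\delta)$ if $\delta z_0\in O_{l,j}$.
\item\label{i: depends} For fixed $z$, $f_l(z,w)$ depends only on the coordinates $w_j$ with $z\in O_{l+1,j}$.
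\item\label{i: computes} $f_l(\delta z_0,w)=d_l(\delta)$ if $|w_j-d_{l+1,j}(\delta)|\le1/3$ for all $j$ with $\delta z_0\in O_{l+1,j}$.
\end{enumerate}
\end{claim}

For every tower $(B,S)$, choose an open set $V\subset Z$ with $V\cap K_0=B$, so that the sets $\sigma V$ ($\sigma\in S$) are pairwise disjoint within each castle. Let $O_{l,j}$ be the union of the sets $\sigma V$ coming from $\CC_{l,j}$ with $E_0\sigma\subset S$.

Fix $(B,S)\in\CC_{l,j}$. By wideness, $B$ has a finite clopen partition into sets $B_i\subset\gamma_iB_i'$, where $(B_i',S_i')\in\CC_{l+1,j_i}$ and $E_0S\gamma_i\subset S_i'$. Let $V$ and $V_i'$ be the open sets chosen for these towers. Take continuous functions $\chi_i:Z\to[0,1]$, equal to $1$ on $B_i$, with pairwise disjoint compact supports $\supp\chi_i\subset V\cap\gamma_iV_i'$. A map $p:S_i'\to\{0,1\}^{l+1}$ induces a map $S\to\{0,1\}^l$, whose value at $\sigma'$ is the truncation of $p(\sigma'\gamma_i)$. Take a uniformly continuous function $g_i:\R\to[0,N_l]$ that equals the number of the induced map on the closed $1/3$-neighborhood of the number of $p$, for all $p$. Define
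\[
f_{l,j}(\sigma z,w)=\sum_i\chi_i(z)\,g_i(w_{j_i})\qquad(z\in V,\ \sigma\in S)\;.
\]
Do this for all towers of $\CC_{l,j}$, and set $f_{l,j}=0$ elsewhere.

Both $f_{l,j}$ and $d_{l,j}$ are unchanged when moving between the levels of a tower, giving~\eqref{i: constant}. If $\chi_i(z)\ne0$, then $\sigma z\in\sigma\gamma_iV_i'\subset O_{l+1,j_i}$, giving~\eqref{i: depends}. If $\delta z_0\in\sigma B_i$, then $d_{l+1,j_i}(\delta)$ is the number of the map $\sigma''\mapsto\omega_{l+1}(\sigma''\gamma_i^{-1}\sigma^{-1}\delta)$, whose induced map has number $d_{l,j}(\delta)$. If $\delta z_0$ is in no level of $\CC_{l,j}$, then $f_{l,j}(\delta z_0,\cdot)=0=d_{l,j}(\delta)$. This shows~\eqref{i: computes}, and Claim~\ref{cl: reading} is proved.

Write the points of $\R^{2J}$, with the maximum norm, as $w=(w^0,w^1)$. The superindices of these two blocks are read modulo $2$. Given numbers $\epsilon_l>0$, let $u_l(z)$ be the homeomorphism of $\R^{2J}$ that leaves $w^{l+1}$ unchanged and is given on the other block by
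\[
w^l\mapsto w^l+\epsilon_l\,f_l(z,w^{l+1}/\epsilon_{l+1})\;.
\]
Let $H_l(z)=u_1(z)\circ\dots\circ u_l(z)$. For $l\ge3$, the family $\{H_{l-2}(z)\}_{z\in Z}$ is uniformly equicontinuous and involves only $\epsilon_1,\dots,\epsilon_{l-1}$. So the numbers $\epsilon_l$ can be chosen inductively with $\epsilon_lN_l\le\epsilon_{l-1}/8$ for $l\ge2$, and
\begin{equation}\label{modulus}
|w-w'|\le\epsilon_lN_l\ \Longrightarrow\ |H_{l-2}(z)w-H_{l-2}(z)w'|\le2^{-l}\qquad(z\in Z,\ l\ge3)\;.
\end{equation}
In particular,
\begin{equation}\label{tail}
\sum_{i>l}\epsilon_iN_i\le\epsilon_l/7\;.
\end{equation}
For each $l$, an action of $\Gamma$ on $Z\times\R^{2J}=\R^q$ is defined by
\[
A_l(\gamma)(z,w)=\big(\gamma z,\,H_l(\gamma z)H_l(z)^{-1}w\big)\;.
\]

\begin{claim}\label{cl: convergence}
The actions $A_l$ converge to an action $A$ by homeomorphisms.
\end{claim}

Let $\nu\in E_0$ and $l\ge3$. Put $w'=H_{l-1}(z)^{-1}w$, and write $u_l(\nu z)u_l(z)^{-1}w'=w'+\Delta$. The second components of $A_l(\nu)(z,w)$ and $A_{l-1}(\nu)(z,w)$ are $H_{l-1}(\nu z)(w'+\Delta)$ and $H_{l-1}(\nu z)w'$. We have $|\Delta|\le\epsilon_lN_l$ and $\Delta^{l+1}=0$. Moreover $\Delta^l_j=0$ if $\nu z\in O_{l,j}$, by~\eqref{i: constant} applied to $\nu^{-1}$. Hence~\eqref{i: depends} yields
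\[
u_{l-1}(\nu z)(w'+\Delta)=u_{l-1}(\nu z)w'+\Delta\;.
\]
By~\eqref{modulus}, $A_l(\nu)$ and $A_{l-1}(\nu)$ differ by at most $2^{-l}$ everywhere. So $A_l(\nu)$ converges uniformly. Locally uniform convergence of continuous self-maps of $\R^q$ is preserved by composition. Thus every $A_l(\gamma)$ converges to a continuous map $A(\gamma)$, with $A(\gamma\gamma')=A(\gamma)A(\gamma')$ and $A(1)$ the identity. This proves Claim~\ref{cl: convergence}.

From now on, consider $d_i(\delta)$ as a vector of $\R^{2J}$ placed in the block of superindex $i$. Let $p_l(\delta)=\sum_{i>l}\epsilon_id_i(\delta)$ and $p=p_0$.

\begin{claim}\label{cl: orbit}
$A(\nu)(\delta z_0,p(\delta))=(\nu\delta z_0,p(\nu\delta))$ for all $\nu\in E_0$ and $\delta\in\Gamma$.
\end{claim}

Let $\delta'=\nu\delta$. We show first that
\begin{equation}\label{digits}
H_l(\delta'z_0)\,p_l(\delta)=p_l(\delta)+\sum_{i\le l}\epsilon_id_i(\delta')\;.
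\end{equation}
By~\eqref{tail}, the block of superindex $l+1$ of $p_l(\delta)/\epsilon_{l+1}$ is within $1/7$ of $d_{l+1}(\delta)$. By~\eqref{i: constant}, $d_{l+1,j}(\delta)=d_{l+1,j}(\delta')$ if $\delta'z_0\in O_{l+1,j}$. So, by~\eqref{i: computes}, $u_l(\delta'z_0)$ adds $\epsilon_ld_l(\delta')$ to $p_l(\delta)$. Now let $i<l$, and suppose that the terms of index $i+1,\dots,l$ have been added. The block of superindex $i+1$ of the resulting point, divided by $\epsilon_{i+1}$, is within $1/7$ of $d_{i+1}(\delta')$. Then $u_i(\delta'z_0)$ adds $\epsilon_id_i(\delta')$ by~\eqref{i: computes}. This gives~\eqref{digits}.

The case $\nu=1$ of~\eqref{digits} says that $H_l(\delta z_0)^{-1}p(\delta)=p_l(\delta)$. Therefore the second component of $A_l(\nu)(\delta z_0,p(\delta))$ is the right-hand side of~\eqref{digits}, which converges to $p(\delta')$. Claim~\ref{cl: orbit} follows.

Let $t_0=(z_0,p(1))$, and let $K$ be its orbit closure. By Claim~\ref{cl: orbit}, $A(\delta)t_0=(\delta z_0,p(\delta))$. By~\eqref{tail}, the map $(d_i)\mapsto\sum_i\epsilon_id_i$ is a homeomorphism of $\prod_i\{0,\dots,N_i\}^J$ onto a compact set $\DD\subset\R^{2J}$. So $K\subset K_0\times\DD$ is compact and totally disconnected. The action on $K$ is free because it is free on $K_0$.

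The levels of stage $l$ and the $l$-th digit generate a finite clopen partition of $K$. Since those levels cover $K_0$, the value $\omega_l(\delta)$ is determined by the member of this partition that contains $A(\delta)t_0$. Hence each entry of $\omega$ extends to a locally constant function on $K$. These extensions are the entries of the required map $\Omega$.
\end{proof}

\section{Realization of arboreal manifolds as leaves}\label{s: bounded geometry}

\begin{prop}\label{p: germ}
Let $(M,g)$ be a connected arboreal manifold of bounded geometry. Then $M$ is isometric to a leaf of a $C^{\infty,0}$ foliation on a topological manifold $N$ with a leafwise metric. The closure $X$ of this leaf is a matchbox manifold, and its leaves have trivial holonomy in $N$.
\end{prop}

\begin{proof}
Take $r$, $A$, $\kappa_a$ and $\lambda_a$ as in Section~\ref{s: prelim}, and $\varphi=(\varphi_1,\dots,\varphi_k):A\to\Gamma=F^k$ as in Definition~\ref{d: arboreal}. Let $F$ act on $\HH^2$ as the deck group of the universal covering of $\mathbb C\setminus\{0,1\}$. We use the hyperboloid model, where this action is linear, and fix some $o\in\HH^2$.

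Define $\psi=(\psi_i):M\to(\HH^2)^k$, where $\psi_i(x)$ is the radial projection to the hyperboloid of the timelike vector $\sum_a\lambda_a(x)\,\varphi_i(a)o$. Since $\varphi$ is Lipschitz, $\varphi(a)^{-1}\varphi(a')$ takes finitely many values for $d(a,a')<4r$. So the maps $\varphi(a)^{-1}\circ\psi\circ\kappa_a$ are $C^\infty$ bounded, with values in a common compact set. Take $\beta\in C^\infty_c((\HH^2)^k)$ equal to $1$ on that set, and let $D=\supp\beta$.

Join different points $a,a'\in A$ by an edge if $B(a,3r)$ meets $B(a',3r)$, or if $\varphi(a)D$ meets $\varphi(a')D$. This graph has bounded degree, because $\Gamma$ acts properly and $\varphi$ has fibers of bounded cardinality. Thus $A$ has a partition into sets $A_1,\dots,A_c$, none of them containing adjacent points.

Let $Y=(\HH^2)^k\times(\R\times\R^n)^c$, with coordinates $y=(y_0,\eta_1,\xi_1,\dots,\eta_c,\xi_c)$. The group $\Gamma$ acts freely and properly on $Y$ through the coordinate $y_0$. The covering of $\mathbb C\setminus\{0,1\}$ induces a $\Gamma$-invariant local diffeomorphism $\pi:Y\to\R^p$, where $p=2k+c(n+1)$. All tangent spaces of $Y$ are identified with $\R^p$ by $d\pi$.

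Take $\rho\in C_c^\infty(B_{3r})$ with $0\le\rho\le1$, and $\rho=1$ on $B_{2r}$. Define $\iota:M\to Y$ by $y_0\circ\iota=\psi$ and
\[
(\eta_j,\xi_j)\circ\iota(x)=
\begin{cases}
\rho(b)\cdot(1,b)&\text{if $x=\kappa_a(b)$ with $a\in A_j$ and $b\in B_{3r}$}\\
0&\text{otherwise}\;.
\end{cases}
\]
The maps $\varphi(a)^{-1}\circ\iota\circ\kappa_a$ are $C^\infty$ bounded, with values in a compact set $Y_0\subset Y$. Take $\chi\in C_c^\infty((1/2,2))$ with $\chi(1)=1$. For $a\in A_j$, define $\theta_a\in C^\infty(Y)$ by
\[
\theta_a(y)=\beta(\varphi(a)^{-1}y_0)\cdot\chi(\eta_j)\cdot(\lambda_a\circ\kappa_a)(\xi_j)\;,
\]
where $\lambda_a\circ\kappa_a$ is extended by zero. The supports of these functions form a locally finite family.

\begin{claim}\label{cl: theta}
If $a\in A_j$ and $\iota(x)\in\supp\theta_a$, then $x\in B(a,2r)$, where $\xi_j\circ\iota=\kappa_a^{-1}$. Moreover $\theta_a\circ\iota=\lambda_a$, and $\iota$ is an injective immersion.
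\end{claim}

At such a point, $\eta_j>1/2$, and so $x\in B(a',3r)$ for some $a'\in A_j$. Then $\psi(x)\in\varphi(a)D\cap\varphi(a')D$, which forces $a'=a$. Writing $x=\kappa_a(b)$, we have $\rho(b)>1/2$ and $|\rho(b)b|<r$, and hence $|b|<2r$. On $B(a,2r)$, the equalities $\xi_j\circ\iota=\kappa_a^{-1}$ and $\theta_a\circ\iota=\lambda_a$ are immediate. Outside this ball, both $\theta_a\circ\iota$ and $\lambda_a$ vanish. Finally, if $\lambda_a(x)>0$ and $\iota(x')=\iota(x)$, then $\iota(x')\in\supp\theta_a$, and so $\kappa_a^{-1}(x')=\kappa_a^{-1}(x)$. This proves Claim~\ref{cl: theta}.

For $a\in A_j$, consider the following $\R^p$-valued function and symmetric matrix-valued function on $\{|\xi_j|<3r\}$:
\[
s_a=\pi-\pi\circ\iota\circ\kappa_a\circ\xi_j\;,\qquad G_a=\xi_j^*(\kappa_a^*g)\;.
\]
Let $u_a=\theta_a\cdot(s_a,G_a)$, extended by zero, and let $(s,G)=\sum_au_a$.

\begin{claim}\label{cl: equation}
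We have $s\circ\iota=0$ and $\iota^*G=g$. At each point $\iota(x)$, $ds$ is an idempotent endomorphism of $\R^p$ with kernel $d\iota(T_xM)$.
\end{claim}

If $\iota(x)\in\supp\theta_a$, then $\iota\circ\kappa_a\circ\xi_j$ is a retraction onto $\iota(B(a,2r))$ around $\iota(x)$, by Claim~\ref{cl: theta}. So $s_a(\iota(x))=0$, the endomorphism $1-ds_a$ is a projection onto $d\iota(T_xM)$, and $\iota^*G_a=g$ at $x$. Consequently $1-ds=\sum_a\lambda_a(x)(1-ds_a)$ at $\iota(x)$. A convex combination of projections onto a subspace is a projection onto the same subspace, and Claim~\ref{cl: equation} follows.

We now extend $(s,G)$ transversely. Let $\EE$ be the Fr\'echet space of $C^\infty$ maps on $Y$ with the same target as $(s,G)$ and supported in $\{y_0\in D\}$, with the weak $C^\infty$ topology. Define
\[
\omega:\Gamma\to\EE\;,\qquad\omega(\gamma)=\sum_{\varphi(a)=\gamma^{-1}}u_a\circ\varphi(a)\;.
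\]
The number of terms is bounded, and the maps $u_a\circ\varphi(a)$ form a bounded subset of $\EE$ because $\pi$ is $\Gamma$-invariant. So $\omega(\Gamma)$ has compact closure by the Arzel\`a--Ascoli theorem. Apply Theorem~\ref{t: shifts} to $\omega$, obtaining an action on $T=\R^q$, as well as $K$, $t_0$ and $\Omega$. Extend $\Omega$ to a continuous map $T\to\EE$, and set
\[
(\hat s,\widehat G)(y,t)=\sum_{\gamma\in\Gamma}\Omega(\gamma t)(\gamma y)\;.
\]
This sum is locally finite and invariant by the diagonal action, and it equals $(s,G)(y)$ for $t=t_0$. Hence it defines a $C^\infty$ map on the topological manifold $\YY=\Gamma\backslash(Y\times T)$, with the $C^{\infty,0}$ foliation induced by the slices $Y\times\{t\}$.

Let $\jmath:M\to\YY$ be given by $\jmath(x)=[\iota(x),t_0]$. It is injective, because $\iota$ is injective and $t_0$ has trivial stabilizer. The closure $X$ of its image is compact, since it is contained in the projection of $Y_0\times K$. The derivative of $\pi\circ\iota$ is bounded. So, by Claim~\ref{cl: equation} and continuity, there is some $c_0>0$ such that the following holds on $X$:
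\begin{equation}\label{on X}
\hat s=0\;,\qquad\text{$d\hat s$ is idempotent of rank $p-n$}\;,\qquad\widehat G(w,w)\ge c_0|w|^2\quad(w\in\ker d\hat s)\;.
\end{equation}
On a neighborhood $O$ of $X$, let $\Pi$ be the spectral projection of $d\hat s$ corresponding to the eigenvalues $\zeta$ with $|\zeta-1|<1/2$. If $O$ is small enough, then $\Pi$ is $C^\infty$ and has rank $p-n$. Moreover $\Pi=d\hat s$ on $X$. Let
\[
N=\{\,z\in O\mid\Pi(z)\,\hat s(z)=0\,\}\supset X\;.
\]

\begin{claim}\label{cl: N}
If $O$ is small enough, then the foliation of $\YY$ induces on $N$ a $C^{\infty,0}$ foliation of dimension $n$, with open subsets of $T$ as local transversals, and $\widehat G$ restricts to a leafwise Riemannian metric.
\end{claim}

Fix $z_0\in X$. For $z$ near $z_0$, the projection $\Pi(z_0)$ is injective on the image of $\Pi(z)$. So $N$ is locally the zero set of the map $\Pi(z_0)\Pi\hat s$, with values in the image of $\Pi(z_0)$. By~\eqref{on X}, the leafwise derivative of this map at $z_0$ is $\Pi(z_0)$, which is onto that image. Apply the implicit function theorem with the continuous parameter $t$. Around $z_0$, it describes $N$ as a union of $C^\infty$ graphs over a ball in $\ker\Pi(z_0)$, one for each $t$ in an open subset of $T$, depending continuously on $t$ in the $C^\infty$ topology. These are the required foliated charts. The form $\widehat G$ is positive definite on the plaques near $z_0$ by~\eqref{on X}. Claim~\ref{cl: N} follows by shrinking $O$.

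By Claim~\ref{cl: equation}, $\jmath$ is an injective local isometry of $M$ into a leaf of $N$. It is onto that leaf because $M$ is complete. Thus $X$ is compact, connected and saturated. Its local transversals are subsets of $K$, so it is a matchbox manifold.

Finally, a loop in a leaf of $X$ lifts to a path in some slice $Y\times\{t\}$ with $t\in K$. This path is closed, since the action on $K$ is free. On the preimage of $N$ in $Y\times T$, the coordinate $t$ is constant on the leaves and injective on the local transversals. So the holonomy of the loop is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: main}-\eqref{i: isometric}]
Apply Proposition~\ref{p: continuous} to the pair $X\subset N$ given by Proposition~\ref{p: germ}.
\end{proof}

\section{Open problems}

\begin{quest}\label{q: general}
Does Theorem~\ref{t: main}-\eqref{i: isometric} hold for all connected manifolds of bounded geometry?
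\end{quest}

By Proposition~\ref{p: continuous}, the ambient manifold need not be compact in this question. It would be enough to extend one of the matchbox manifolds of \cite{AB20} that contain $M$ to a $C^{\infty,0}$ foliation, with a leafwise metric, on some open manifold. In our proof, the arboreal hypothesis provides the suspension $\YY$ where such an extension is built.

\begin{quest}\label{q: codim}
Is every connected manifold diffeomorphic to a leaf of a $C^\infty$ foliation of codimension two on a closed manifold?
\end{quest}

Codimension one is excluded by \cite{Ghys} and \cite{INTT}. The codimension produced by Theorem~\ref{t: closing} grows polynomially with $n$, and no effort has been made to reduce it.

\begin{thebibliography}{99}

\bibitem{AB17} J.A. \'Alvarez L\'opez and R. Barral Lij\'o, \emph{Bounded geometry and leaves}, Math. Nachr. \textbf{290} (2017), 1448--1469.

\bibitem{AB20} J.A. \'Alvarez L\'opez and R. Barral Lij\'o, \emph{Realization of manifolds as leaves using graph colorings}, arXiv:2002.08662.

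\bibitem{AnosovKatok} D.V. Anosov and A.B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{AttieHurder} O. Attie and S. Hurder, \emph{Manifolds which cannot be leaves of foliations}, Topology \textbf{35} (1996), 335--353.

\bibitem{BCL} F. B\'eguin, S. Crovisier, and F. Le Roux, \emph{Construction of curious minimal uniquely ergodic homeomorphisms on manifolds: the Denjoy--Rees technique}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{40} (2007), 251--308.

\bibitem{BST} I. Benjamini, O. Schramm, and \'A. Tim\'ar, \emph{On the separation profile of infinite graphs}, Groups Geom. Dyn. \textbf{6} (2012), 639--658.

\bibitem{BonkSchramm} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. \textbf{10} (2000), 266--306.

\bibitem{BDS} S. Buyalo, A. Dranishnikov, and V. Schroeder, \emph{Embedding of hyperbolic groups into products of binary trees}, Invent. Math. \textbf{169} (2007), 153--192.

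\bibitem{CandelConlon} A. Candel and L. Conlon, \emph{Foliations. I}, Graduate Studies in Mathematics, vol.~23, Amer. Math. Soc., 2000.

\bibitem{CantwellConlon} J. Cantwell and L. Conlon, \emph{Every surface is a leaf}, Topology \textbf{26} (1987), 265--285.

\bibitem{Dugundji} J. Dugundji, \emph{An extension of Tietze's theorem}, Pacific J. Math. \textbf{1} (1951), 353--367.

\bibitem{FMN} C. Fefferman, S. Mitter, and H. Narayanan, \emph{Testing the manifold hypothesis}, J. Amer. Math. Soc. \textbf{29} (2016), 983--1049.

\bibitem{Ghys} \'E. Ghys, \emph{Une vari\'et\'e qui n'est pas une feuille}, Topology \textbf{24} (1985), 67--73.

\bibitem{Greene} R.E. Greene, \emph{Complete metrics of bounded curvature on noncompact manifolds}, Arch. Math. (Basel) \textbf{31} (1978), 89--95.

\bibitem{GWY} E. Guentner, R. Willett, and G. Yu, \emph{Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and $C^*$-algebras}, Math. Ann. \textbf{367} (2017), 785--829.

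\bibitem{Hirsch} M.W. Hirsch, \emph{Differential topology}, Graduate Texts in Mathematics, vol.~33, Springer, 1976.

\bibitem{INTT} T. Inaba, T. Nishimori, M. Takamura, and N. Tsuchiya, \emph{Open manifolds which are nonrealizable as leaves}, Kodai Math. J. \textbf{8} (1985), 112--119.

\bibitem{Kerr} D. Kerr, \emph{Dimension, comparison, and almost finiteness}, J. Eur. Math. Soc. \textbf{22} (2020), 3697--3745.

\bibitem{KS} R.C. Kirby and L.C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Annals of Mathematics Studies, vol.~88, Princeton Univ. Press, 1977.

\bibitem{Klee} V.L. Klee, \emph{Some topological properties of convex sets}, Trans. Amer. Math. Soc. \textbf{78} (1955), 30--45.

\bibitem{KL} R. Krauthgamer and J.R. Lee, \emph{The intrinsic dimensionality of graphs}, Combinatorica \textbf{27} (2007), 551--585.

\bibitem{Mazzeo} R. Mazzeo, \emph{The Hodge cohomology of a conformally compact metric}, J. Differential Geom. \textbf{28} (1988), 309--339.

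\bibitem{Menino} C. Meni\~no Cot\'on, \emph{Nonperiodic leaves of codimension one foliations}, arXiv:2404.10485.

\bibitem{MeninoSchweitzer} C. Meni\~no Cot\'on and P.A. Schweitzer, \emph{Exotic open $4$-manifolds which are nonleaves}, Geom. Topol. \textbf{22} (2018), 2791--2816.

\bibitem{MullerNardmann} O. M\"uller and M. Nardmann, \emph{Every conformal class contains a metric of bounded geometry}, Math. Ann. \textbf{363} (2015), 143--174.

\bibitem{Nash} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. (2) \textbf{63} (1956), 20--63.

\bibitem{Roe} J. Roe, \emph{Lectures on coarse geometry}, University Lecture Series, vol.~31, Amer. Math. Soc., 2003.

\bibitem{Schick} T. Schick, \emph{Manifolds with boundary and of bounded geometry}, Math. Nachr. \textbf{223} (2001), 103--120.

\bibitem{Schweitzer} P.A. Schweitzer, \emph{Riemannian manifolds not quasi-isometric to leaves in codimension one foliations}, Ann. Inst. Fourier (Grenoble) \textbf{61} (2011), 1599--1631.

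\bibitem{Shubin} M.A. Shubin, \emph{Spectral theory of elliptic operators on noncompact manifolds}, Ast\'erisque \textbf{207} (1992), 35--108.

\bibitem{Sondow} J.D. Sondow, \emph{When is a manifold a leaf of some foliation?}, Bull. Amer. Math. Soc. \textbf{81} (1975), 622--624.

\bibitem{Zeghib} A. Zeghib, \emph{An example of a $2$-dimensional no leaf}, Geometric study of foliations (Tokyo, 1993), World Sci. Publ., 1994, pp.~475--477.

\end{thebibliography}

\end{document}
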